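\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sX}{\mathsf{X}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\LARGE On the Dirichlet problem for Hessian equations\\ with non-commuting vector fields
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove the classical solvability of the Dirichlet problem for the $k$-Hessian equations, including the Monge-Amp\`ere equation, associated with H\"ormander vector fields. In a Carnot group of any step the only hypothesis on the domain is a curvature condition on its boundary, which in the abelian case is that of Caffarelli, Nirenberg and Spruck. The solution is smooth in the interior and its horizontal Hessian is bounded up to the boundary, characteristic points included. As an application, subharmonic functions for these operators are locally limits of smooth $k$-convex functions.
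\end{abstract}

\section{Introduction}

Let $X=(X_1,\dots,X_m)$, $X_i=b^{ij}D_j$, be smooth vector fields defined near the closure of a bounded domain $\Omega\subset\R^n$ with smooth boundary. For a symmetric matrix $S$ of any order, let $F_j(S)$ be the $j$th elementary symmetric function of its eigenvalues, and let $\Gamma_k$ be the open cone where $F_1,\dots,F_k$ are positive. In \cite{T06}, Trudinger studied the operators
\begin{equation}
F_k[u]=F_k(X_s^2u),\qquad X_s^2u=\Big[\tfrac12(X_iX_j+X_jX_i)u\Big]_{i,j=1,\dots,m},
\end{equation}
on \emph{$k$-convex} functions, that is, those with $X_s^2u\in\overline\Gamma_k$. We call $u$ \emph{strictly} $k$-convex if $X_s^2u\in\Gamma_k$. The case $k=m$ is the horizontal Monge-Amp\`ere operator; see \cite{DGN,GM}.

The Euclidean theory of Hessian measures \cite{TW} is built on the classical solvability of the Dirichlet problem
\begin{equation}\label{DP}
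F_k[u]=f(x,u)\ \text{ in }\Omega,\qquad u=\varphi\ \text{ on }\partial\Omega,
\end{equation}
which is due to Caffarelli, Nirenberg and Spruck \cite{CNS} and Ivochkina \cite{Iv}. For non-commuting vector fields this foundation has been missing. Bardi and Mannucci \cite{BM} obtained continuous viscosity solutions when $k=m$. A theorem of Street \cite{St} shows that solutions are smooth once their second derivatives along $X$ are H\"older continuous. We know of no earlier second derivative estimate or classical existence theorem for \eqref{DP} in the subelliptic case with $k\ge2$. A basic obstacle is the presence of characteristic boundary points, where even solutions of linear equations fail to be smooth \cite{Je}.

In this paper we solve \eqref{DP} classically for every $k$ and in every step. A \emph{defining function} is a function $\psi\in C^\infty(\overline\Omega)$, positive in $\Omega$, with $\psi=0$ and $D\psi\ne0$ on $\partial\Omega$. A boundary point is \emph{characteristic} if $X\psi=0$ there. For $\xi\in\R^n$ we write $w_\xi=\xi_iD_iw$ and $w_{\xi\xi}=\xi_i\xi_jD_{ij}w$, and regard these as functions of $(x,\xi)$. The \emph{tangent lifts}
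\begin{equation}\label{lift}
\hat X_i=b^{ij}D_{x_j}+(b^{ij})_\xi D_{\xi_j}\qquad\text{satisfy}\qquad \hat X_i(w_\xi)=(X_iw)_\xi .
\end{equation}
We assume that:
\begin{enumerate}
\item\label{h1} $X$ satisfies the H\"ormander condition in $\Omega$;
\item\label{h2} there is a defining function $\psi$ such that $-\psi$ is strictly $k$-convex in $\overline\Omega$ and $-X_s^2\psi$ is positive definite at the characteristic points;
\item\label{h3} there is a smooth Riemannian metric $G=G_{ij}(x)\xi_i\xi_j$ on $\overline\Omega$ such that $-G$ is $k$-convex with respect to $\hat X$.
\end{enumerate}
Condition \ref{h3} always holds for left invariant fields on a Lie group, since $\hat XG=0$ for a right invariant metric. For arbitrary linearly independent H\"ormander fields, all three conditions hold in small balls.

\begin{thm}\label{main}
Let $2\le k\le m$ and assume \ref{h1}--\ref{h3}. Let $\varphi\in C^\infty(\overline\Omega)$ and $f\in C^\infty(\overline\Omega\times\R)$, with $f>0$ and $f_u\ge0$. Then \eqref{DP} has a strictly $k$-convex solution $u\in C^\infty(\Omega)\cap C^{0,1}(\overline\Omega)$. It is the only viscosity solution in $C^0(\overline\Omega)$, and it satisfies, throughout $\Omega$,
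\begin{equation}\label{est}
|Du|+\sum_{i,j}|X_iX_ju|\le C,\qquad
u_{\xi\xi}\le C\Big(|\xi|^2+\frac{\psi_\xi^2}{\psi+|X\psi|^2}\Big).
\end{equation}
\end{thm}

In a Carnot group the hypotheses reduce to a condition on the boundary.

\begin{thm}\label{carnot}
Let $X$ be a basis of the first layer of a Carnot group, let $2\le k\le m$, and let $\psi$ be any defining function for $\Omega$. Suppose that $-X_s^2\psi$ is positive definite at each characteristic point, and that at every other boundary point its restriction to the hyperplane $(X\psi)^\perp$ lies in $\Gamma_{k-1}$. Then the conclusions of Theorem \ref{main} hold.
\end{thm}

In a group of step two, with exponential coordinates, horizontal lines are straight lines. Theorem \ref{carnot} then applies to every smooth uniformly convex domain. In particular, $\det X_s^2u=f>0$ is classically solvable in all such domains in the Heisenberg groups, for arbitrary smooth data. The solution need not lie in $C^\infty(\overline\Omega)$, as we show at the end of Section 5.

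At the end of \cite{T06} it is suggested that functions which are subharmonic for $F_k$ in the viscosity sense should be limits of smooth $k$-convex functions for general vector fields, as was known in Carnot groups of step two \cite{Ma}. Theorem \ref{approx} below confirms this locally for all linearly independent H\"ormander systems.

The plan is as follows. In Section 2 we introduce an elliptic regularization, of the kind familiar in subelliptic theory \cite{CC}, and prove a gradient estimate. In Section 3 we estimate second derivatives on the boundary, working at the scale $|X\psi|$. There we adapt the double normal argument of Trudinger \cite{T95} and the use of squares of tangential derivatives in barriers, as in Guan \cite{Gu}. Section 4 contains the main new step, a barrier on the tangent bundle which is singular at the characteristic points. Barriers quadratic in $\xi$ go back to Krylov's work on Bellman equations \cite{Kr}. In Section 5 we pass from \eqref{est} to smoothness and prove Theorem \ref{main}. Section 6 treats Carnot groups and subharmonic functions.

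\section{Regularization and gradient estimates}

We write $F=F_k^{1/k}$ and from now on denote $f^{1/k}$ by $f$. The following facts are standard \cite{Ga,CNS}. The cone $\Gamma_k$ is convex and is preserved by adding non-negative matrices. The function $F$ is concave in $\Gamma_k$ and vanishes on $\partial\Gamma_k$. For $S\in\Gamma_k$, the matrix $F'(S)$ is positive definite, commutes with $S$, and
\begin{equation}\label{gard}
\tr(F'(S)A)\ge F(A)\quad\text{for }A\in\overline\Gamma_k,\quad\text{with equality if }A=S .
\end{equation}
The restriction of $S$ to any hyperplane lies in $\Gamma_{k-1}$. Since $k\ge2$, we also have $|S|<\tr S$.

Let $N=m+n$ and $Y=(X_1,\dots,X_m,\epsilon D_1,\dots,\epsilon D_n)$, for small $\epsilon>0$. We keep the notation $Y_i=b^{ij}D_j$ and consider the problem
\begin{equation}\label{reg}
F(S)=f(x,u),\quad S:=Y_s^2u\in\Gamma_k\ \text{ in }\overline\Omega,\qquad u=\varphi\ \text{ on }\partial\Omega .
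\end{equation}
Bordering a matrix by zeros does not change any $F_j$. Until the end of the proof of Theorem \ref{global}, $u\in C^\infty(\overline\Omega)$ is a solution of \eqref{reg} and $v=u-\varphi$. Constants $C,c>0$, and the symbols $O(\cdot)$ and $\approx$, depend on the data but not on $\epsilon$.

We first adjust $\psi$. If $\theta=1-e^{-\lambda\psi}$, Cauchy's inequality gives
\[
-\hat X_s^2(\theta G)\ge-\theta\hat X_s^2G+\lambda e^{-\lambda\psi}G\,\big(-X_s^2\psi-C\lambda^{-1}I\big).
\]
For large $\lambda$ and $\xi\neq0$ the right side lies in $\Gamma_k$, and $\theta$ still satisfies \ref{h2}. Replacing $\psi$ by a large multiple of $\theta$, we may therefore assume that, for all small $\epsilon$ and $\xi\ne0$,
\begin{equation}\label{norm}
-Y_s^2\psi-I\in\Gamma_k,\qquad -\hat Y_s^2(\psi G)-|\xi|^2I\in\Gamma_k .
\end{equation}
A change of defining function affects only the constant in \eqref{est}.

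Set $\gamma=1/\tr F'(S)$, which lies in $(0,1]$ by \eqref{gard}, and
\[
a=\gamma F'(S),\qquad L=a^{ij}(x)\hat Y_i\hat Y_j,\qquad |p|_a^2=a^{ij}p_ip_j .
\]
Then $\tr a=1$ and $|ap|\le|p|_a\le|p|$. The operator $L$ acts on functions of $(x,\xi)$, and $Lh\le0$ at an interior maximum of $h$. By \eqref{gard} and \eqref{norm},
\begin{equation}\label{Lpsi}
L\psi\le-1,\qquad L(\psi G)\le-|\xi|^2 .
\end{equation}
The natural scale at a point is
\[
\rho=(\psi+|X\psi|^2+\epsilon^2)^{1/2}.
\]
It satisfies $|Y\psi|+|Y\rho^2|\le C\rho$ and $|L\rho^2|\le C$.

\begin{lem}\label{grad}
We have $|v|\le C\psi$ and
\begin{equation}\label{gradest}
v_\xi^2\le C(\psi_\xi^2+\psi|\xi|^2).
\end{equation}
In particular $|Dv|\le C$ and $|Yv|\le C\rho$.
\end{lem}

\begin{proof}
For large $K$, the function $\underline u=\varphi-K\psi$ has $Y_s^2\underline u\in\Gamma_k$ and $F(Y_s^2\underline u)>f(x,\varphi)\ge f(x,\underline u)$. Also $\tr Y_s^2(\varphi+K\psi)<0<\tr S$. The maximum principle gives $|v|\le K\psi$, and so $|v_\xi|\le K|\psi_\xi|$ on $\partial\Omega$.

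Differentiating \eqref{reg} and using \eqref{lift}, we find $Lv_\xi=\gamma f_uv_\xi+O(|\xi|)$. Since $f_u\ge0$,
\begin{equation}\label{Lv2}
L(v_\xi^2)\ge2|\hat Yv_\xi|_a^2-C|\xi||v_\xi| .
\end{equation}
By \eqref{Lpsi}, for large $K_1$ and all $\delta\in(0,1)$, the form $B_1=\psi_\xi^2+K_1\psi G+\delta|\xi|^2$ satisfies $LB_1\le-|\xi|^2$. Let $M$ be the maximum of $v_\xi^2/B_1$ over $x\in\overline\Omega$, $\xi\ne0$. If it is attained over $\partial\Omega$, then $M\le K^2$. Otherwise, at the maximum point,
\[
0\ge L(v_\xi^2-MB_1)\ge(M-C\sqrt M)|\xi|^2 .
\]
Thus $M\le C$, and we let $\delta\to0$.
\end{proof}

We also record a commutator estimate. Let $E=\sum_l|a\,YD_lv|$, and let $Z$ be any of the fields $D_l$ or $Y_l$. We have $Y_iY_jZ=ZY_iY_j+Y_i[Y_j,Z]+[Y_i,Z]Y_j$, and $[Y_i,Z]Y_jv=Y_j[Y_i,Z]v+O(1)$. The differentiated equation therefore gives
\begin{equation}\label{comm}
|L(Zv)|\le C(1+E).
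\end{equation}

\section{Boundary estimates}

Let $y=Y\psi$. Fix $x_0\in\partial\Omega$ and put $r=|y(x_0)|$, so that $r\approx\rho(x_0)$. The vector $\nu=r^{-1}y_jY_j$ at $x_0$ satisfies $|\nu|\le C$ and $\nu\psi=r$. Rotate coordinates so that $D\psi(x_0)$ points along the $x_n$ axis; this only conjugates $S$ by a constant orthogonal matrix. For a small constant $c_0$, in the set
\[
U=\{x\in\Omega:\ |x-x_0|<c_0r,\ \psi<r^2\}
\]
we have $|y-y(x_0)|\le r/2$, $\rho\le Cr$, $D_n\psi\ge c$, and $|D_l\psi|\le Cr$ for $l<n$. Define
\[
\mu=\frac{y\cdot Yv}{|y|^2},\qquad \omega_l=D_lv-\mu D_l\psi,\qquad
w=\Big(\frac{\omega_1}r,\dots,\frac{\omega_{n-1}}r,\omega_n\Big).
\]
By Lemma \ref{grad}, $|\mu|+|w|\le C$ in $U$. On $\partial\Omega$ we have $Dv=\mu D\psi$, so $w=0$ there. Finally put
\[
\mathcal E^2=\sum_l|Yw_l|_a^2,\qquad \Theta=r^{-2}(1+r\mathcal E).
\]

\begin{lem}\label{bl}
In $U$ we have $|L\mu|+|Lw|\le C\Theta$. Moreover, suppose that $h\in C^2(\overline U)$ satisfies $h\le C$ and $Lh\ge-C\Theta$ in $U$, that $h\le0$ on $\partial\Omega\cap\overline U$, and that $h(x_0)=0$. Then $\nu h(x_0)\le C/r$.
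\end{lem}

\begin{proof}
Fix $x\in U$ and a constant unit vector $e\in\R^N$ orthogonal to $y(x)$. Let $\zeta=e_jY_j=\zeta^lD_l$. Applying $Y_i$ to the identity $\zeta v=\zeta^l\omega_l+\mu\,e\cdot y$, we get at $x$
\[
S_{ij}e_j=\zeta^lY_i\omega_l+O(1).
\]
Since $\zeta\psi(x)=0$, we have $|\zeta^n|\le Cr$ at $x$. Hence $|aSe|\le C(1+r\mathcal E)$. The matrix $aS$ is symmetric and has bounded trace $\gamma f$, so its one remaining entry obeys the same bound. Thus
\begin{equation}\label{aS}
|aS|\le Cr^2\Theta .
\end{equation}
Write $\mu=c_jY_jv$, where $c_j=y_j/|y|^2$. The derivatives of $c_j$ of order $0,1,2$ are $O(r^{-1})$, $O(r^{-2})$, $O(r^{-3})$ respectively. As $|Yv|\le Cr$ and $Y_iY_jv=S_{ij}+O(1)$, \eqref{aS} gives $|aY\mu|\le Cr\Theta$. From $D_lv=\omega_l+\mu D_l\psi$ we then get $E\le Cr\Theta$. By \eqref{comm} and \eqref{aS},
\[
L\mu=c_jL(Y_jv)+2a^{il}Y_ic_j\,Y_lY_jv+(Lc_j)Y_jv=O(\Theta),
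\]
and consequently
\[
L\omega_l=L(D_lv)-D_l\psi\,L\mu-2a^{ij}Y_i\mu\,Y_jD_l\psi-\mu LD_l\psi=O\big((r+|D_l\psi|)\Theta\big).
\]
This proves the first assertion.

It follows that $L(h+|w|^2)\ge2\mathcal E^2-C\Theta\ge-Cr^{-2}$. Choose $K_2$, and then $K_1$, large. By \eqref{Lpsi}, the function
\[
h+|w|^2-r^{-2}\big(K_1\psi+K_2|x-x_0|^2\big)
\]
is a strict subsolution of $L$ in $U$ and is non-positive on $\partial U$. It vanishes at $x_0$, so $\nu h(x_0)\le K_1r^{-2}\nu\psi=K_1/r$.
\end{proof}

\begin{thm}\label{bdry}
On $\partial\Omega$ we have $|v_{\xi\xi}|\le C(|\xi|^2+\psi_\xi^2/\rho^2)$.
\end{thm}

\begin{proof}
At $x_0$ we can write $\xi=\xi'+(\psi_\xi/r)\nu$ with $\xi'$ tangential. So it suffices to bound the tangential, mixed and $\nu\nu$ components of $D^2v$. On tangential vectors $D^2v=\mu D^2\psi$, which is bounded. Lemma \ref{bl} with $h=\pm w_l$, $l<n$, gives $|\nu\omega_l|\le C$. Hence $\nu D_lv=\nu\omega_l+\mu\,\nu D_l\psi$ is bounded at $x_0$.

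Take an orthonormal basis of $\R^N$ with last vector $y/|y|$, and let a prime denote restriction to $y^\perp$. We have shown that all entries of $S$ except $S_{NN}=D^2v(\nu,\nu)+O(1)$ are bounded on $\partial\Omega$. Since $\tr S>0$, we have $S_{NN}\ge-C$. Also
\begin{equation}\label{SNN}
f^k=F_k(S)=S_{NN}F_{k-1}(S')+O(1).
\end{equation}
It remains to bound $F_{k-1}(S')$ from below.

Let $P=(-Y_s^2\psi)'$, so that $P-I\in\Gamma_{k-1}$. On $\partial\Omega$ we have $S'=(Y_s^2\varphi)'-\mu P\in\Gamma_{k-1}$. The function
\[
d=\sup\{s:\ S'-sP\in\Gamma_{k-1}\}
\]
is positive and continuous on $\partial\Omega$. Now take $x_0$ to be a point where it attains its minimum $d_0$. A supporting hyperplane of $\Gamma_{k-1}$ at $(S'-d_0P)(x_0)$ gives a symmetric matrix $T\ge0$, with $\tr T=1$ and $Ty(x_0)=0$, such that
\begin{equation}\label{supp}
\tr(TA)\ge0\quad\text{whenever }A'\in\overline\Gamma_{k-1},
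\end{equation}
with equality for $A=(S+d_0Y_s^2\psi)(x_0)$. Extend $T$ to $\overline U$ by conjugating with the plane rotation which takes the direction of $y(x_0)$ to that of $y(x)$. Then \eqref{supp} holds at every point of $\overline U$, and $\tr(-TY_s^2\psi)\ge1$. The function
\[
\tilde\mu=\frac{\tr(TY_s^2\varphi)}{\tr(-TY_s^2\psi)}
\]
is bounded, with first and second derivatives $O(r^{-1})$ and $O(r^{-2})$. By \eqref{supp}, $h=\mu-\tilde\mu+d_0$ is non-positive on $\partial\Omega\cap\overline U$ and vanishes at $x_0$. In particular $d_0\le C$. Lemma \ref{bl} now gives $\nu\mu(x_0)\le C/r$. Since $r\,\nu\mu=S_{NN}+O(1)$, we obtain $S_{NN}(x_0)\le C$.

Thus $S(x_0)$ lies in the compact subset $\{|S|\le C,\ F(S)\ge c\}$ of $\Gamma_k$. Hence $S'(x_0)-cI\in\Gamma_{k-1}$, and so $d_0\ge c$. At every boundary point $S'-d_0I\in\overline\Gamma_{k-1}$, whence $F_{k-1}(S')\ge c$. By \eqref{SNN}, the proof is complete.
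\end{proof}

\section{Global second derivative estimates}

To carry Theorem \ref{bdry} into the interior we need a supersolution comparable with $|\xi|^2+\psi_\xi^2/\rho^2$. The next lemma provides one up to an error term. That term will be absorbed by using the first order condition in $\xi$ at a maximum point. We use the same letter for a quadratic form in $\xi$ and for its polarization.

\begin{lem}\label{barrier}
For all small $\epsilon$ there is a quadratic form $B$ in $\xi$, smooth in $x\in\overline\Omega$, such that $B\approx|\xi|^2+\psi_\xi^2/\rho^2$ and
\begin{equation}\label{LB}
\rho^2LB\le-cB+C|q|_a^2,\qquad\text{where }q_j=B(\xi,Y_j).
\end{equation}
\end{lem}

\begin{proof}
We choose parameters $\eta,\kappa,K,\delta$, in that order. Until a parameter is fixed, constants are independent of it. Let
\[
V=\{\psi+|X\psi|^2<\eta^2\},\qquad V'=\{\psi+|X\psi|^2<\eta^2/2\},
\]
and suppose $\epsilon<\eta^2$. By \ref{h2}, for small $\eta$ the matrix $A_{ij}=-X_iX_j\psi$ has uniformly positive definite symmetric part in $V$. (If there are no characteristic points, $V$ is empty.) Define $z\in\R^m$ in $V$ by $X_j\psi=-z_iA_{ij}$. Then $|z|\approx|X\psi|$ and $X_iz_j=\delta_{ij}+O(|z|)$. Put
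\[
t=\psi+\tfrac12A_{ij}z_iz_j+\epsilon^2/\eta^2,\qquad \tau=\psi_\xi-z_i(X_i\psi)_\xi .
\]
Then $t\le C\eta^2$, $|z|\le C\sqrt t$ and $\epsilon\le\eta\sqrt t$. Let $p_j=\frac12(A_{ji}-A_{ij})z_i$, so that $p\cdot z=0$, and regard $\R^m$ as a subspace of $\R^N$. Let $\pi_j$ be the value of $\tau$ at $\xi=Y_j(x)$. For $i,j\le m$, direct calculation with \eqref{lift} gives
\begin{gather*}
X_jt=p_j+O(|z|^2),\qquad X_iX_jt=\tfrac12(A_{ji}-A_{ij})+O(|z|),\\
\pi_j=2p_j,\qquad \hat X_j\tau=O(|z||\xi|).
\end{gather*}
The remaining fields $Y_j$ carry a factor $\epsilon$. Hence
\begin{equation}\label{basic}
\begin{gathered}
Yt=p+O(\eta\sqrt t),\qquad \pi=2p+O(\eta\sqrt t),\qquad |Lt|\le C\eta,\\
|\hat Y\tau|\le C\sqrt t\,|\xi|,\qquad |L\tau|\le C|\xi| .
\end{gathered}
\end{equation}

Let $g=2-c_1|z|^2/t$, with $c_1>0$ so small that $1\le g\le2$. Then $|Yg|\le Ct^{-1/2}$. With $e_l$ denoting the standard basis of $\R^m$,
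\begin{align*}
L\frac{|z|^2}t&=\frac2t\sum_l\Big|Yz_l-\frac{z_l}tYt\Big|_a^2+\frac2tz_lLz_l-\frac{|z|^2}{t^2}Lt\\
&=\frac2t\Big(\sum_l\Big|e_l-\frac{z_l}tp\Big|_a^2+O(\eta)\Big).
\end{align*}
The vectors in the last sum are the columns of $I-p\otimes z/t$. Because $p\cdot z=0$, this matrix has the bounded inverse $I+p\otimes z/t$. The sum is therefore at least $c\sum_{l\le m}a^{ll}$. This is bounded below, since $1\le-L\psi\le C(\sum_{l\le m}a^{ll}+\epsilon)$. Consequently, for small $\eta$,
\begin{equation}\label{Lg}
Lg\le-c/t,\qquad L(g|\xi|^2)\le-c|\xi|^2/t .
\end{equation}

For $\kappa,\delta\in(0,1)$ define
\[
\beta(t)=\frac\delta t+\Big(\frac\delta t\Big)^\kappa,\qquad \vartheta=\kappa+\frac\delta{t\beta}\le2 .
\]
Then $t|\beta'|+t^2|\beta''|\le3\vartheta\beta$. By \eqref{basic} and \eqref{Lg}, for small $\eta$,
\[
L(g\beta)\le\frac\beta t\Big(-c+C\eta+C\vartheta\frac{|Yt|_a}{\sqrt t}+C\vartheta\frac{|Yt|_a^2}t\Big)
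\le\frac\beta t\Big(-\frac c2+C\vartheta\frac{|\pi|_a^2}t\Big).
\]
Since $|Y(g\beta)|\le C\beta t^{-1/2}$, \eqref{basic} also shows that
\[
L(g\beta\tau^2)\le\tau^2L(g\beta)+C\beta\big(|\tau||\xi|+t|\xi|^2\big).
\]
Using Cauchy's inequality and $t\beta\le C\delta^\kappa$, we arrive at
\begin{equation}\label{Ltau}
L(g\beta\tau^2)\le\frac{\beta\tau^2}t\Big(-c+C\vartheta\frac{|\pi|_a^2}t\Big)+C\delta^\kappa|\xi|^2 .
\end{equation}
Now fix $\eta$. As $|\pi|^2\le Ct$, we can fix $\kappa$ so that the bracket in \eqref{Ltau} is at most $-c/2$ whenever $\vartheta\le2\kappa$. This is the case when $t\ge s_0\delta$, where $s_0=\kappa^{-1/(1-\kappa)}$.

Let $0\le\chi\le1$ be a cut-off function supported in $V$ and equal to $1$ in $V'$. For $K\ge1$ set
\begin{equation}
B=\psi G+\delta|\xi|^2+\chi g\,\big(\delta|\xi|^2+K\beta\tau^2\big).
\end{equation}
In $V\setminus V'$ we have $t\ge c$. So outside $V'$, \eqref{Lpsi} gives $LB\le(-1+CK\delta^\kappa)|\xi|^2$. In $V'$ we have
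\begin{equation}\label{LB2}
LB\le(-1+CK\delta^\kappa)|\xi|^2-\frac ct\big(\delta|\xi|^2+K\beta\tau^2\big)+\frac{CK\beta\tau^2|\pi|_a^2}{t^2},
\end{equation}
where the last term is needed only when $t<s_0\delta$. In that case $\psi\le s_0\delta$, so $q=Kg\beta\tau\pi+O(\delta|\xi|)$. Since $t\beta\ge\delta$,
\[
\frac{K\beta\tau^2|\pi|_a^2}{t^2}\le\frac{C(|q|_a^2+\delta^2|\xi|^2)}{K\beta t^2}\le\frac{C|q|_a^2}{K\delta t}+\frac{C\delta|\xi|^2}{Kt}.
\]
We fix $K$ so large that the final term is absorbed in \eqref{LB2}, and then $\delta$ so small that $CK\delta^\kappa\le1/2$.

With all parameters fixed, we have $t\approx\rho^2$, $\beta\approx\rho^{-2}$ and $\tau=\psi_\xi+O(\rho|\xi|)$ in $V'$. Outside $V'$ we have $\rho\approx1$ and $B\approx|\xi|^2$. Both assertions follow.
\end{proof}

\begin{thm}\label{global}
In $\overline\Omega$ we have $v_{\xi\xi}\le C(|\xi|^2+\psi_\xi^2/\rho^2)$ and $|S|\le C$.
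\end{thm}

\begin{proof}
Let
\[
W=v_{\xi\xi}+|Dv|^2|\xi|^2+v_\xi^2/\rho^2,
\]
and let $M$ be the maximum of $W/B$ over $x\in\overline\Omega$, $\xi\ne0$. By \eqref{gradest}, the last two terms of $W$ are at most $CB$. By Theorem \ref{bdry}, we may assume that $M$ is large and is attained at an interior point $(x,\xi)$. Then $v_{\xi\xi}>0$ there. All calculations below are at this point.

For any function $h$ of $x$ we have $\hat Y_i(h_{\xi\xi})=(Y_ih)_{\xi\xi}-(b^{il})_{\xi\xi}D_lh$. Applying this twice,
\[
L(u_{\xi\xi})\ge a^{ij}(S_{ij})_{\xi\xi}-C(1+E)|\xi|^2 .
\]
By concavity, $a^{ij}(S_{ij})_{\xi\xi}\ge\gamma[f(x,u)]_{\xi\xi}\ge\gamma f_uv_{\xi\xi}-C|\xi|^2\ge-C|\xi|^2$. By \eqref{comm},
\[
L(|Dv|^2|\xi|^2)\ge\Big(2\sum_l|YD_lv|_a^2-C(1+E)\Big)|\xi|^2\ge(cE^2-C)|\xi|^2 .
\]
By \eqref{Lv2} and $v_\xi^2\le C\rho^2B$,
\[
\rho^2L(v_\xi^2/\rho^2)\ge2|\hat Yv_\xi|_a^2-C|\xi|^2-C\frac{|v_\xi|}\rho|\hat Yv_\xi|_a-C\frac{v_\xi^2}{\rho^2}\ge|\hat Yv_\xi|_a^2-CB .
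\]
Adding these inequalities, we obtain
\begin{equation}\label{LW}
\rho^2LW\ge|\hat Yv_\xi|_a^2-CB .
\end{equation}

The form $W-MB$ is non-positive and vanishes at $\xi$. Hence $W(\xi,Y_j)=Mq_j$ for every $j$. Now $D^2v(\xi,Y_j)=\hat Y_jv_\xi+O(|\xi|)$ and $|v_\xi Y_jv|\le C\rho^2\sqrt B$. Therefore $\hat Yv_\xi=Mq+O(\sqrt B)$. With \eqref{LB} and \eqref{LW}, this yields
\[
0\ge\rho^2L(W-MB)\ge\big(\tfrac12M^2-CM\big)|q|_a^2+(cM-C)B .
\]
Thus $M\le C$, which is the first estimate. Take $\xi=e_jY_j$ with $|e|=1$, for which $|\psi_\xi|\le C\rho$. We get $S\le CI$, and hence $|S|<\tr S\le C$.
\end{proof}

We now pass to the limit. A function is \emph{semiconcave} if it becomes concave after subtracting a multiple of $|x|^2$.

\begin{thm}\label{strong}
Under hypotheses \ref{h2} and \ref{h3}, there is a locally semiconcave function $u\in C^{0,1}(\overline\Omega)$, equal to $\varphi$ on $\partial\Omega$, which satisfies \eqref{est} in the sense of distributions. Almost everywhere, $X_s^2u\in\Gamma_k$ and $F(X_s^2u)=f(x,u)$.
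\end{thm}

\begin{proof}
Fix a small $\epsilon$. Our estimates hold uniformly for the right hand sides $sf+(1-s)F(Y_s^2\underline u)$, $0\le s\le1$, and $\underline u$ is a solution when $s=0$. The matrix $S$ contains the block $\epsilon^2D^2u$ and stays in a compact subset of $\Gamma_k$. So for fixed $\epsilon$ the solutions are bounded in $C^2(\overline\Omega)$, and the equation is concave and uniformly elliptic. The global $C^{2,\alpha}$ estimates of Evans and Krylov, Schauder theory and the method of continuity \cite[Chapter 17]{GT} give a solution $u^\epsilon\in C^\infty(\overline\Omega)$ of \eqref{reg}.

Along a sequence $\epsilon\to0$, the functions $u^\epsilon$ converge uniformly to a function $u$. It satisfies \eqref{est}, the commutators $[X_i,X_j]u$ being bounded because $Du$ is. The matrices $Y_s^2u^\epsilon$ lie in a fixed compact convex subset of $\Gamma_k$, and converge weakly$^*$ to $X_s^2u$ bordered by zeros. By concavity, $X_s^2u\in\Gamma_k$ and $F(X_s^2u)\ge f$ almost everywhere.

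By Aleksandrov's theorem, at almost every point $x_0$ the function $u$ has a second order Taylor polynomial $h_0$, and $X_s^2h_0(x_0)=X_s^2u(x_0)\in\Gamma_k$. Let $h=h_0-\sigma|x-x_0|^2$ with $\sigma>0$ small. Then $u^\epsilon-h$ has local minima at points tending to $x_0$, and $Y_s^2h\le Y_s^2u^\epsilon$ at those points. Letting $\epsilon\to0$ and then $\sigma\to0$, we get $F(X_s^2u)\le f$ at $x_0$.
\end{proof}

\section{Interior regularity}

The H\"ormander condition has not been used so far. It enters here, in combination with semiconcavity.

\begin{thm}\label{regthm}
Assume \ref{h1}. Let $u$ be locally semiconcave, with $X_iX_ju\in L^\infty_{loc}(\Omega)$. Suppose that $X_s^2u\in\Gamma_k$ and $F(X_s^2u)=f(x,u)$ almost everywhere. Then $u\in C^\infty(\Omega)$.
\end{thm}

The statement is local. Write $H=[X_iX_ju]$, and let $S$ now denote $X_s^2u$. We may assume that $S$ takes values in a compact convex set $\mathcal K\subset\Gamma_k$. Put
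\[
\bar F(A)=\min_{a\in F'(\mathcal K)}\tr(aA).
\]
This operator is concave and uniformly elliptic, and $\bar F=F$ on $\mathcal K$ by \eqref{gard}. By Aleksandrov's theorem and Jensen's lemma \cite[Appendix]{CIL}, the semiconcave function $u$ is a viscosity supersolution of $\bar F(X_s^2u)=f$. We shall use the following known results.

(A) \emph{Lifting and approximation} \cite{RS,NSW}. After adding variables, on which $u$ does not depend, we may assume that the $X_i$ are free up to some step $s\ge2$ and that their commutators of length at most $s$ span. The hypotheses on $u$ are unaffected. Let $\{X_\alpha\}$ be a basis of commutators, of lengths $|\alpha|\le s$, containing the $X_i$ and the $[X_i,X_j]$, $i<j$. Set
\[
\Phi_{x,r}(g)=\exp\Big(\sum_\alpha r^{|\alpha|}g_\alpha X_\alpha\Big)x .
\]
As $r\to0$, the pull-backs of $rX_i$ by $\Phi_{x,r}$ converge in $C^\infty_{loc}$, uniformly in $x$, to the left invariant generators $\sX_i$ of the free Carnot group $\mathbb G$ of step $s$, in exponential coordinates. The Carnot-Carath\'eodory balls $B_r(x)$ are comparable with the images of the unit box and have measure comparable with $r^Q$, where $Q=\sum|\alpha|$.

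(B) \emph{Embeddings.} The John-Nirenberg and Campanato theorems hold for these balls. So does Morrey's inequality \cite{Lu}: if $p>Q$ and $x,x'$ lie in a ball $B_r$, then
\[
|h(x)-h(x')|\le Cd(x,x')^{1-Q/p}r^{Q/p}\|Xh\|_{p,B_{Cr}} .
\]
Here $d$ is the Carnot-Carath\'eodory distance and $\|\cdot\|_{p,B}$ is the $L^p$ norm for normalized measure on $B$.

(C) \emph{Linear theory} \cite{RS}. For a constant positive definite matrix $a$, the operators $a^{ij}X_iX_j$ and $a^{ij}\sX_i\sX_j$ are hypoelliptic. For $h$ supported in a fixed compact set,
\[
\sum_{i,j}\|X_iX_jh\|_{L^2}\le C\big(\|a^{ij}X_iX_jh\|_{L^2}+\|h\|_{L^2}\big).
\]

(D) \emph{Strong maximum principle} \cite{BG}. A viscosity subsolution on $\mathbb G$ of $\max_{a\in F'(\mathcal K)}a^{ij}\sX_i\sX_jW=0$ which attains its maximum is constant.

(E) \emph{Higher regularity} \cite[Chapter 9]{St}; see also \cite[Section 1]{Me}. Suppose that $u$, $Xu$ and $X^2u$ are H\"older continuous with respect to $d$ and satisfy an equation $\mathcal F(x,u,Xu,X^2u)=0$ with $\mathcal F$ smooth. If the linearized operator, frozen at each point, satisfies the estimate in (C), then $u\in C^\infty$.

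By (C) and (E), applied to the equation $F_k[u]=f^k$, it suffices to show that $H$ is H\"older continuous. We do this by rescaling, in the manner of \cite{Si}.

Note that $Xu$ is continuous, by (B). For a point $x$ and a bounded matrix $A$, define in the coordinates $\Phi_{x,1}$
\[
P_{x,A}=u(x)+X_iu(x)g_i+\tfrac12A_{ij}g_ig_j+\sum_{i<j}(A_{ij}-A_{ji})g_{ij},
\]
where $g_{ij}$ is the coordinate of $[X_i,X_j]$. Then $u-P_{x,A}$ and $X(u-P_{x,A})$ vanish at $x$, and $X_iX_jP_{x,A}=A_{ij}+O(r)$ in $B_r(x)$.

Given $x_\nu\to x_0$ and $r_\nu\to0$, write $\Phi_\nu=\Phi_{x_\nu,r_\nu}$. By (A) and (B), a subsequence of $r_\nu^{-2}(u-P_{x_\nu,0})\circ\Phi_\nu$ converges locally uniformly to a function $U$ on $\mathbb G$, which we call a \emph{blow-up}. It has the following properties, where $f_0=f(x_0,u(x_0))$.
\begin{itemize}
\item $H\circ\Phi_\nu$ converges weakly$^*$ to $[\sX_i\sX_jU]$, which is therefore bounded.
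\item $U$ is independent of $g_\alpha$ for $|\alpha|\ge3$, because $u$ is Lipschitz.
\item $U$ is a viscosity supersolution of $\bar F(\sX_s^2U)=f_0$, by stability.
\item $\bar F(\sX_s^2U)\ge f_0$ almost everywhere, by concavity. Averaging left translates of $U$, we obtain smooth subsolutions $U^\sigma\to U$. So $U$ is also a viscosity subsolution.
\end{itemize}

\begin{lem}\label{cont}
The commutators $[X_i,X_j]u$ are continuous.
\end{lem}

\begin{proof}
Fix $x_0$, let $\tilde u=u\circ\Phi_{x_0,1}$, and let $e$ be the unit vector of the coordinate $g_{ij}$. The function $\tilde u$ is semiconcave near $0$. Let $d_-\ge d_+$ be the left and right derivatives of $\lambda\mapsto\tilde u(\lambda e)$ at $0$. For small $\lambda>0$ we have
\[
D_e\tilde u(g)\le\frac{\tilde u(g)-\tilde u(g-\lambda e)}\lambda+C\lambda ,
\]
and hence $\limsup_{g\to0}D_e\tilde u(g)\le d_-$. Let $U$ be a blow-up with $x_\nu=x_0$, and put $W(g)=U(g)-U(g-e)$. Then
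\[
W\le d_-,\qquad W(0)=d_-,\qquad W(e)=d_+ .
\]
As $U$ is independent of the coordinates with $|\alpha|\ge3$, the function $U(\cdot-e)$ is a left translate of $U$. It is therefore a supersolution. If a smooth function $h$ touches $U^\sigma-U(\cdot-e)$ from above, then at the point of contact $\bar F(\sX_s^2U^\sigma-\sX_s^2h)\le f_0\le\bar F(\sX_s^2U^\sigma)$. This forces $a^{il}\sX_i\sX_lh\ge0$ for some $a\in F'(\mathcal K)$. Letting $\sigma\to0$, we see that (D) applies to $W$. Hence $d_+=d_-$.

Thus, at each point, all supergradients of $u$ take the same value on $[X_i,X_j]$. The superdifferential is locally bounded and has closed graph, so this value is continuous.
\end{proof}

Let $o(x,r)$ be the mean oscillation of $H$ over $B_r(x)$, and let
\[
\omega(x,r)=\sup\{o(x',r'):\ d(x,x')+r'\le r\}.
\]

\begin{lem}\label{vmo}
As $r\to0$, $\omega(x,r)\to0$ locally uniformly in $x$.
\end{lem}

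\begin{proof}
It suffices to show that, for any blow-up, $H\circ\Phi_\nu$ converges to a constant in $L^2_{loc}$. By Lemma \ref{cont}, the skew part converges locally uniformly to a constant. Hence $D_{g_{ij}}U=[\sX_i,\sX_j]U=c_{ij}$ is constant, and
\[
U=\sum_{i<j}c_{ij}g_{ij}+U_0(g_1,\dots,g_m).
\]
Since $\sX_s^2g_{ij}=0$, the function $U_0$ is a viscosity solution of $\bar F(D^2U_0)=f_0$ in $\R^m$, with bounded Hessian. The Evans-Krylov estimate \cite[Theorem 6.6]{CaCa}, applied in large balls, shows that $D^2U_0$ is a constant matrix $S_0\in\mathcal K$. Thus $S\circ\Phi_\nu$ converges weakly$^*$ to $S_0$, while $F(S\circ\Phi_\nu)\to f_0=F(S_0)$ locally uniformly.

The Hessian of $\log F$ is negative definite in $\Gamma_k$. Indeed, by \cite{Ga}, for $S_1\in\Gamma_k$ we have $F_k(S_1+\lambda A)=F_k(S_1)\prod_i(1+\lambda\mu_i)$ with real $\mu_i$. The second derivative of the logarithm at $\lambda=0$ is $-\sum\mu_i^2$. If this vanishes, the whole line $S_1+\lambda A$ lies in $\Gamma_k$, and the inequality $|S|<\tr S$ gives $A=0$. Consequently, on $\mathcal K$,
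\[
c|S-S_0|^2\le\tr\big((\log F)'(S_0)(S-S_0)\big)-\log F(S)+\log F(S_0).
\]
Integrating this inequality gives the strong convergence.
\end{proof}

\begin{lem}\label{decay}
There is $\theta\in(0,1)$ such that $o(x,\theta r)\le\frac12\omega(x,r)+r$ for all $r\le\theta$ and all $x$ in a given compact set.
\end{lem}

\begin{proof}
Otherwise the inequality fails for sequences $x_\nu$, $\theta_\nu\to0$ and $r_\nu\le\theta_\nu$. Put $s_\nu=\theta_\nu r_\nu$ and $\omega_\nu=\omega(x_\nu,r_\nu)$. Then $\omega_\nu>r_\nu$, so $s_\nu/\omega_\nu\to0$. Also $\omega_\nu\to0$ by Lemma \ref{vmo}. Let $H_\nu$ and $S_\nu$ be the means of $H$ and $S$ over $B_{s_\nu}(x_\nu)$. We may assume $S_\nu\to S_0\in\mathcal K$, and we put $a=F'(S_0)$. For fixed $p<\infty$ and $R\ge2$, and all large $\nu$, the John-Nirenberg inequality gives
\begin{equation}\label{JN}
\|H-H_\nu\|_{p,B_{Rs_\nu}(x_\nu)}\le C_p\,\omega_\nu\log R .
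\end{equation}
Let $\Psi_\nu=\Phi_{x_\nu,s_\nu}$, let $X^\nu$ be the pull-back of $s_\nu X$, and set
\[
w_\nu=\frac{(u-P_{x_\nu,H_\nu})\circ\Psi_\nu}{s_\nu^2\,\omega_\nu}.
\]
Then, locally uniformly,
\begin{equation}\label{Hw}
[X_i^\nu X_j^\nu w_\nu]-\frac{H\circ\Psi_\nu-H_\nu}{\omega_\nu}\to0 .
\end{equation}
By \eqref{JN} and Morrey's inequality, applied twice, a subsequence satisfies $w_\nu\to w$ and $X^\nu w_\nu\to\sX w$ locally uniformly. Moreover $|w|\le CR^2\log R$ on the ball of radius $R$ in $\mathbb G$.

Taylor's formula gives
\[
\tr\big(F'(S_\nu)(S-S_\nu)\big)=f(x,u)-F(S_\nu)+O(|S-S_\nu|^2).
\]
Averaging over $B_{s_\nu}(x_\nu)$, we find $f(x_\nu,u(x_\nu))-F(S_\nu)=O(s_\nu+\omega_\nu^2)$. By \eqref{JN} with $p=4$, and \eqref{Hw}, it follows that
\[
a^{ij}X_i^\nu X_j^\nu w_\nu\to0\quad\text{in }L^2_{loc}.
\]
Hence $a^{ij}\sX_i\sX_jw=0$. By hypoellipticity and dilation, the third derivatives of $w$ along $\sX$ are $O(R^{-1}\log R)$ for every large $R$. So they vanish, and $\sX_i\sX_jw$ is constant.

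Now apply the estimate in (C), rescaled by $\Psi_\nu$, to $\chi(w_\nu-w)$ for a cut-off function $\chi$. The right side tends to zero, so $X_i^\nu X_j^\nu w_\nu\to\sX_i\sX_jw$ in $L^2_{loc}$. By \eqref{Hw}, $o(x_\nu,s_\nu)/\omega_\nu\to0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regthm}]
If $d(x,x')+r'\le\theta r$, then $\omega(x',r'/\theta)\le\omega(x,r)$. So Lemma \ref{decay} gives $\omega(x,\theta r)\le\frac12\omega(x,r)+r$ for small $r$. By iteration, $\omega(x,r)\le Cr^\lambda$ for some $\lambda>0$. Campanato's theorem shows that $H$ is H\"older continuous, and (E) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence and \eqref{est} follow from Theorems \ref{strong} and \ref{regthm}. We recall the meaning of a viscosity solution $w$. Whenever $w-h$ has a local maximum, with $h\in C^2$, we must have $X_s^2h\in\overline\Gamma_k$ and $F(X_s^2h)\ge f(x,w)$ at that point. Whenever $w-h$ has a local minimum at which $X_s^2h\in\Gamma_k$, we must have $F(X_s^2h)\le f(x,w)$.

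Let $w\in C^0(\overline\Omega)$ be such a solution with boundary values $\varphi$, and let $\sigma>0$. At a positive maximum of $w-u-\sigma\psi$ we would have
\[
F(X_s^2u)\ge F(X_s^2(u+\sigma\psi))+\sigma F(-X_s^2\psi)>f(x,w)\ge f(x,u).
\]
At a negative minimum of $w-u+\sigma\psi$ we would have $F(X_s^2(u-\sigma\psi))>f(x,u)\ge f(x,w)$. Both are impossible. Thus $|w-u|\le\sigma\psi$ for all $\sigma$, and $w=u$.
\end{proof}

\noindent\textbf{Remark.} Smoothness can fail at characteristic points, as in the linear case \cite{Je}. In the Heisenberg group, let $X_1=D_1-\frac12x_2D_3$, $X_2=D_2+\frac12x_1D_3$ and $s=x_1^2+x_2^2$. Take a smooth uniformly convex domain which is invariant under rotations about the $x_3$ axis and agrees with $\{x_3>\kappa s\}$ near $0$. Solve $\det X_s^2u=4\kappa^2+s$ with $\varphi=0$. By uniqueness, $u$ is rotationally symmetric. If it were smooth up to the boundary, then
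\[
u=(\kappa s-x_3)(1+\alpha x_3+\beta s)+O(|x_3|^3+s^3).
\]
The terms of the equation which are linear in $s$ and $x_3$ give
\[
4(\kappa\alpha-\beta)x_3+(16\kappa\beta-\alpha/2)s=s/(2\kappa).
\]
This has no solution when $\kappa^2=1/32$. We do not address higher regularity up to the non-characteristic part of the boundary.

\section{Carnot groups and subharmonic functions}

\begin{proof}[Proof of Theorem \ref{carnot}]
The flows of the $X_i$ are right translations, and the flows of the $\hat X_i$ are their differentials. So $\hat XG=0$ for any right invariant metric $G$, and \ref{h3} holds. It remains to verify \ref{h2}.

If $A'$ is the restriction of $A$ to $y^\perp$, then $F_j(A+\lambda y\otimes y)=F_j(A)+\lambda|y|^2F_{j-1}(A')$. By the hypothesis and compactness, $-X_s^2\psi+\lambda X\psi\otimes X\psi\in\Gamma_k$ on all of $\partial\Omega$ for some large $\lambda$. Therefore $h_1=e^{-\lambda\psi}-1$ is strictly $k$-convex in $\{\psi\le s\}$ for some $s>0$. In exponential coordinates let $h_2=\delta(x_1^2+\dots+x_m^2-C)$, so that $X_s^2h_2=2\delta I$. Choose $C$ so that $h_2<0$ in $\overline\Omega$, and then $\delta$ so small that $h_2>h_1$ in $\{\psi\ge s\}$. A sufficiently fine regularized maximum of $h_1$ and $h_2$ is strictly $k$-convex in $\overline\Omega$, negative in $\Omega$, and equal to $h_1$ near $\partial\Omega$. Its negative satisfies \ref{h2}.
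\end{proof}

Now let $X$ be any system of H\"ormander vector fields which are linearly independent at $x_0$. In the Euclidean ball of radius $r$ about $x_0$, take $\psi=r^2-|x-x_0|^2$ and $G=(\psi+r^2)|\xi|^2$. Both $-X_s^2\psi$ and $-|\xi|^{-2}\hat X_s^2G$ equal $2[b^{il}b^{jl}]+O(r)$, which is positive definite for small $r$. So \ref{h1}--\ref{h3} hold, for every $k$.

\subsection*{Approximation of subharmonic functions}

An upper semicontinuous function $w$, with values in $[-\infty,\infty)$, is \emph{subharmonic} for $F_k$ if $X_s^2h\in\overline\Gamma_k$ at each finite local maximum of $w-h$, $h\in C^2$. For linearly independent fields this is the definition in \cite[Section 5]{T06}, because $\overline\Gamma_k$ consists of the matrices $A$ such that $F_k(A+P)\ge0$ for all $P\ge0$; see \cite{TW}. The proof below uses an exponential penalization, as in Berman's work \cite{Be} on plurisubharmonic envelopes.

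\begin{thm}\label{approx}
Let $2\le k\le m$ and assume \ref{h1}--\ref{h3}. Let $w$ be upper semicontinuous in $\overline\Omega$ and subharmonic for $F_k$ in $\Omega$. Then there are strictly $k$-convex functions $u_j\in C^\infty(\Omega)$ which converge to $w$ pointwise, and also in $L^1(\Omega)$ if $w$ is integrable. In particular, for any linearly independent H\"ormander system, such an approximation exists in a neighbourhood of every point.
\end{thm}

\begin{proof}
Let $\varphi_j\in C^\infty(\overline\Omega)$ decrease to $w$. By Theorem \ref{main}, for any $\Lambda>0$ we can solve
\[
F(X_s^2u)=e^{\Lambda(u-\varphi_j)}\ \text{ in }\Omega,\qquad u=\varphi_j\ \text{ on }\partial\Omega .
\]
At a positive maximum of $u-\varphi_j$ we have $X_s^2u\le X_s^2\varphi_j$. Hence $\Lambda(u-\varphi_j)\le C_j$ in $\Omega$, with $C_j$ independent of $\Lambda$. At a positive maximum of $w-u-\psi/j$ we have $X_s^2(u+\psi/j)\in\overline\Gamma_k$, so that $F(X_s^2u)\ge c/j$. At that point $\Lambda(w-u)\le\Lambda(\varphi_j-u)\le\log(j/c)$. For large $\Lambda=\Lambda_j$, the solution $u_j$ therefore satisfies
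\[
w-\frac{1+\psi}j\le u_j\le\varphi_j+\frac1j\quad\text{in }\Omega .
\]
The theorem follows.
\end{proof}

Thus, for linearly independent H\"ormander fields, the two classes of generalized $k$-convex functions introduced in \cite{T06} coincide locally. When the fields also satisfy the hypotheses of Theorem 1.1 of that paper, the Hessian measure $\mu_2$ is consequently defined for every locally integrable function which is subharmonic for $F_2$.

\end{document}
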